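\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{thmtools,thm-restate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{conjecture}{Conjecture}
\newtheorem{problem}{Problem}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dist}{dist}
\newcommand{\dic}{\vec{\chi}}

\title{Counterexample to the El-Zahar--Erd\H{o}s Conjecture\\ and Polynomial Bound for Semialgebraic Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Two sets of vertices of a graph are anticomplete if they are disjoint and no edge joins them.
In 1985, El-Zahar and Erd\H{o}s asked whether, for every $c$, a graph with bounded clique number and large enough chromatic number contains two anticomplete sets of chromatic number at least $c$.
They proved this for $c=3$, where it amounts to finding two anticomplete odd cycles.
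We show that the answer is negative for every $c \geqslant 5$: there are graphs of arbitrarily large girth and chromatic number in which any two subgraphs of chromatic number at least $5$ are joined by an edge.
This also refutes a conjecture of Nguyen, Scott, and Seymour on tournaments.
One step of the construction resembles the argument by which Bonamy et al.\ exclude two anticomplete odd cycles from complements of unit ball graphs.

On the other hand, the answer is positive for every $c$ on semialgebraic graphs of bounded complexity.
For such graphs in $\mathbb R^d$ with clique number $\omega$, a chromatic number of order $c\,\omega^{2d}$ suffices.
\end{abstract}

\section{Introduction}\label{sec:intro}

A graph can have a large chromatic number without containing a triangle, or indeed any short cycle~\cite{Erdos59}.
Much of the theory of $\chi$-boundedness asks which induced subgraphs such a graph must contain; see the survey of Scott and Seymour~\cite{SS20}.
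One of the most basic questions of this kind is whether the chromatic number can be witnessed twice, in two places that do not interact.
Two sets of vertices are \emph{anticomplete} if they are disjoint and no edge has an end in each.
The following statement was raised as a question by El-Zahar and Erd\H{o}s~\cite{EE85}, and is now usually named after them.

\begin{conjecture}[El-Zahar--Erd\H{o}s]\label{conj:ee}
For all positive integers $w$ and $c$, there is an integer $f(w,c)$ such that every graph $G$ with $\omega(G) \leqslant w$ and $\chi(G) \geqslant f(w,c)$ has two anticomplete sets, each inducing a subgraph of chromatic number at least $c$.
\end{conjecture}

In this paper, we disprove Conjecture~\ref{conj:ee}, and we prove it for semialgebraic graphs.

\paragraph*{Previous results.}
The case $c=2$ concerns graphs with no two anticomplete edges, and was settled by Wagon~\cite{Wagon80}.
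The case $c=3$ concerns graphs with no two anticomplete odd cycles, and was settled by El-Zahar and Erd\H{o}s~\cite{EE85}.
Dvo\v{r}\'ak and Pek\'arek~\cite{DP23} bounded the chromatic number when any fixed number of pairwise anticomplete odd cycles is excluded.
To our knowledge, the conjecture was open for every $c \geqslant 4$, even on triangle-free graphs.

The closest results for general $c$ are due to Nguyen, Scott, and Seymour~\cite{NSS24}.
Under the hypotheses of the conjecture, they find two anticomplete sets, one of chromatic number at least $c$ and the other of \emph{minimum degree} at least $c$.
They also show that graphs of very large minimum degree with no $K_{t,t}$ subgraph have two anticomplete sets of large minimum degree.
In another paper~\cite{NSStour}, they conjecture that every tournament of large dichromatic number has two disjoint sets $A$ and $B$, both of large dichromatic number, with all arcs between them directed from $A$ to $B$.
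They show that this implies Conjecture~\ref{conj:ee}, and Klingelhoefer and Newman~\cite{KN24} proved the converse.

Graphs with no two anticomplete odd cycles also arise in geometry.
Bonamy et al.~\cite{Bonamy21} proved that complements of disk graphs and of unit ball graphs have this property, and derived approximation schemes for \textsc{Maximum Clique}.
Their argument for unit balls has two steps.
First, since the two cycles are odd, a needle moving along one of them becomes parallel to a needle moving along the other.
Second, the two parallel needles are opposite sides of a convex quadrangle, whose diagonals are longer in total than these sides.
A long diagonal then forces an edge between the cycles.

\paragraph*{Our results.}
We force an edge between any two subgraphs of chromatic number at least $5$.

\begin{restatable}{theorem}{main}\label{thm:main}
For all integers $m \geqslant 2$ and $g \geqslant 3$, there is a graph $G$ of chromatic number $m$ and girth greater than $g$ such that, of any two anticomplete sets of $G$, at least one induces a $4$-colorable subgraph.
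Moreover, $\alpha(G) \leqslant 2|V(G)|/m$.
\end{restatable}

Thus $f(w,c)$ does not exist for any $w \geqslant 2$ and $c \geqslant 5$.
It exists for $c \leqslant 3$, so the only remaining value is $c=4$, which we do not decide.
Theorem~\ref{thm:main} also shows that minimum degree cannot be replaced by chromatic number in the results of~\cite{NSS24}, even when $K_{2,2}$ is excluded.

The conjecture on tournaments fails as well, with an explicit constant.

\begin{restatable}{theorem}{tournaments}\label{thm:tournaments}
There are tournaments of arbitrarily large dichromatic number with the following property.
If $A$ and $B$ are disjoint sets of vertices and all arcs between them go from $A$ to $B$, then $A$ or $B$ has dichromatic number at most $8$.
\end{restatable}

However, counterexamples cannot be described by a bounded number of polynomial inequalities of bounded degree and dimension.
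Graphs with such a description are called \emph{semialgebraic} (see Section~\ref{sec:prelim}).
They include shift graphs, intersection graphs of segments, boxes, or balls in any fixed dimension, and the complements of all these.

\begin{restatable}{theorem}{semialgebraic}\label{thm:semialgebraic}
For all $d,t \geqslant 1$ there is a constant $C$ such that the following holds for every integer $c \geqslant 2$.
Every $(d,t)$-semialgebraic graph $G$ with $\chi(G) > C\,c\,\omega(G)^{2d}$ has two anticomplete sets, each of chromatic number at least $c$.
\end{restatable}

The next three paragraphs outline the proofs.

\paragraph*{Two odd cycles on a line}
Draw a graph with its vertices on a line.
A walk around an odd cycle cannot reverse its direction at every step, so some vertex has a neighbor on each side.
Given two graphs with such a vertex, we find an edge in each and a \emph{diagonal}, going from one edge to the other, which strictly contains both edges.
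Unlike the statement for unit balls, this one involves no fixed unit of length.
We can therefore apply it at many scales at once.

\paragraph*{A random graph with one scale for each pair}
We replace each vertex of $K_m$ by a large independent set, called a \emph{layer}, and each edge by a sparse random bipartite graph.
Every pair of layers has its own average degree, and the degree of a pair is much larger than that of the pairs it contains.
A set of vertices \emph{activates} a pair if it is not too small, at the scale of that pair, in either of the two layers.
We show that a set of chromatic number at least $5$ activates pairs on both sides of some layer.
For two such sets, the diagonal has such a large degree that it must carry an edge between them.

Sparse random blow-ups are classical; see Erd\H{o}s~\cite{Erdos59} and Ne\v{s}et\v{r}il and R\"odl~\cite{NR89}.
The fact that small subgraphs of sparse random graphs are $3$-colorable goes back to Erd\H{o}s~\cite{Erdos62}.
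Random graphs with widely separated scales were used by Pyber, R\"odl, and Szemer\'edi~\cite{PRS95}.
What we add is the way the scales are assigned to the pairs.

\paragraph*{Bisecting the chromatic number}
The needles of~\cite{Bonamy21} become parallel because two antipodal curves on the sphere intersect.
For Theorem~\ref{thm:semialgebraic} we use antipodality in higher dimension.
It yields a version of the polynomial partition of Guth and Katz~\cite{GK15} in which the parts have large chromatic number.
Every vertex is adjacent to all or none of the vertices of most parts, and this gives either two anticomplete sets or a large clique.

\paragraph*{Organization}
Section~\ref{sec:prelim} contains the definitions and the quoted theorems.
Section~\ref{sec:line} treats graphs drawn on a line.
In Section~\ref{sec:construction} we prove Theorem~\ref{thm:main}, and in Section~\ref{sec:tournaments} we deduce Theorem~\ref{thm:tournaments}.
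Section~\ref{sec:semialgebraic}, which is independent of these three sections, proves Theorem~\ref{thm:semialgebraic}.
Section~\ref{sec:remarks} lists some open problems.

\section{Preliminaries}\label{sec:prelim}

We write $[m]=\{1,\ldots,m\}$.

\paragraph*{Graph notations}
All graphs are finite and simple.
The chromatic number, clique number, and independence number of $G$ are $\chi(G)$, $\omega(G)$, and $\alpha(G)$.
For $X \subseteq V(G)$, we write $\chi(X)$ for the chromatic number of the induced subgraph $G[X]$.
The \emph{girth} is the length of a shortest cycle.
A vertex $u$ is \emph{mixed} on $X$ if $X$ contains both a neighbor and a non-neighbor of $u$.
Here $u$ counts as a non-neighbor of itself.

The \emph{dichromatic number} $\dic(X)$ of a set $X$ of vertices of a tournament is the least number of parts in a partition of $X$ into sets inducing transitive subtournaments.

\paragraph*{A tail bound}
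Consider finitely many independent events whose probabilities sum to $\mu$, and let $k$ be a positive integer.
By a union bound over the sets of $k$ events,
\begin{equation}\label{eq:tail}
\Pr(\text{at least $k$ of the events occur}) \leqslant \frac{\mu^k}{k!} \leqslant \Big(\frac{\mathrm e\mu}{k}\Big)^k.
\end{equation}

\paragraph*{Semialgebraic graphs}
A graph is \emph{$(d,t)$-semialgebraic} if its vertices are distinct points of $\mathbb R^d$ and there are real polynomials $f_1,\ldots,f_t$ in $2d$ variables, of degree at most $t$, such that the signs of $f_1(u,v),\ldots,f_t(u,v)$ in $\{-,0,+\}$ determine whether two distinct vertices $u$ and $v$ are adjacent.
We write $Z(h)$ for the real zero set of a polynomial $h$.
The next two theorems are only used in Section~\ref{sec:semialgebraic}.

\begin{theorem}[Borsuk--Ulam, see~\cite{Matousek03}]\label{thm:bu}
Every continuous map $\Phi \colon S^k \to \mathbb R^k$ satisfying $\Phi(-x)=-\Phi(x)$ for all $x$ has a zero.
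\end{theorem}

\begin{theorem}[Warren~\cite{Warren68}; Barone and Basu~\cite{BB12}]\label{thm:components}
For all $d$ and $k$ there is a constant $K_0$ with the following property.
Let $h$ and $P$ be non-zero real polynomials in $d$ variables, of degrees at most $\Delta \geqslant 1$ and at most $k$, respectively.
Then $\mathbb R^d \setminus Z(h)$ has at most $K_0\Delta^d$ connected components, and $Z(P)$ meets at most $K_0\Delta^{d-1}$ of them.
\end{theorem}

\section{Two odd cycles on a line}\label{sec:line}

A \emph{pair} is a couple $(i,j)$ with $1 \leqslant i<j \leqslant m$.
We view the edges of a graph on $[m]$ as pairs.
The \emph{rank} of a pair is
\[
\rk(i,j):=\binom{j-1}{2}+(j-i).
\]
This numbers the pairs from $1$ to $\binom m2$ in the order
\[
(1,2),\quad (2,3),\ (1,3),\quad (3,4),\ (2,4),\ (1,4),\quad (4,5),\ \ldots
\]
We will use two properties of this order.
\begin{itemize}
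\item[(R1)] If $j<j'$, then $\rk(i,j)<\rk(i',j')$ for all $i<j$ and $i'<j'$.
\item[(R2)] If $i'<i<j$, then $\rk(i,j)<\rk(i',j)$.
\end{itemize}

A vertex $b$ of a graph on $[m]$ is \emph{straight} if it has neighbors $a$ and $c$ with $a<b<c$.
A graph with no straight vertex is bipartite, since every edge joins a vertex that has a larger neighbor to a vertex that has none.
In particular, every odd cycle has a straight vertex.
The next lemma is our counterpart of the quadrangle argument of~\cite{Bonamy21}.

\begin{lemma}\label{lem:diagonal}
Let $H$ and $H'$ be graphs on $[m]$, each with a straight vertex.
Then there are an edge $e$ of $H$, an edge $e'$ of $H'$, an end $x$ of $e$, and an end $x' \neq x$ of $e'$, such that the pair with ends $x$ and $x'$ has larger rank than both $e$ and $e'$.
\end{lemma}

\begin{proof}
Let $(a,b)$ and $(b,c)$ be edges of $H$, and let $(a',b')$ and $(b',c')$ be edges of $H'$.
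The statement is symmetric in $H$ and $H'$, so we may assume that $b \leqslant b'$.
Then $a<b \leqslant b'<c'$.
Take $e=(a,b)$, $e'=(b',c')$, $x=a$, and $x'=c'$.
We have $\rk(a,b)<\rk(a,c')$ by (R1), and $\rk(b',c')<\rk(a,c')$ by (R2).
\end{proof}

\section{Graphs with no two anticomplete 5-chromatic subgraphs}\label{sec:construction}

We fix $m \geqslant 2$ and $g \geqslant 3$, and set $M:=\binom m2$.
We define \emph{thresholds} $\theta_k$ and \emph{degrees} $D_k$ by
\[
\theta_0:=(10m)^{-12}, \qquad D_k:=\theta_{k-1}^{-3}, \qquad \theta_k:=D_k^{-6} \qquad (1 \leqslant k \leqslant M).
\]
The thresholds decrease with $k$ and the degrees increase.
They depend only on $m$.

Let $n$ be an integer, large in terms of $m$ and $g$.
The vertex set of our graph is the union of $m$ disjoint independent sets $V_1,\ldots,V_m$, the \emph{layers}.
For a set $A$ of vertices, we write $A_i:=A \cap V_i$.
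We say that $A$ \emph{activates} a pair $(i,j)$ of rank $k$ if
\[
|A_i| \geqslant \theta_k n \quad\text{and}\quad |A_j| \geqslant \theta_k n.
\]
The activated pairs are the edges of a graph $H_A$ on $[m]$.
If $A' \subseteq A$, then $H_{A'}$ is a subgraph of $H_A$.

\subsection{The random construction}

\begin{lemma}\label{lem:random}
If $n$ is large enough, there is a graph $G$ of girth greater than $g$, with independent layers $V_1,\ldots,V_m$, such that the following hold.
\begin{enumerate}
\item[(i)] Each layer has between $n/2$ and $n$ vertices, and $|V(G)| \geqslant (m-\frac12)n$.
\item[(ii)] If $(i,j)$ has rank $k$, then $G[V_i \cup V_j]$ has maximum degree at most $D_k^2$.
\item[(iii)] If $(i,j)$ has rank $k$, then there is an edge between any sets $X \subseteq V_i$ and $Y \subseteq V_j$ with $|X|,|Y| \geqslant \theta_{k-1}n$.
\item[(iv)] Every set of vertices that activates no pair induces a $3$-colorable subgraph.
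\end{enumerate}
\end{lemma}

\begin{proof}
Start with $m$ layers of exactly $n$ vertices.
For each pair $(i,j)$, of rank $k$, join each vertex of layer $i$ to each vertex of layer $j$ with probability $D_k/n$.
All choices are independent.
Call the resulting graph $G_0$.
We bound the probabilities of four bad events.

\medskip\noindent\emph{Large sets with no edge between them.}
Let $X$ and $Y$ be as in (iii).
The probability that no edge joins them is at most
\[
\exp(-D_k\theta_{k-1}^2n)=\exp(-n/\theta_{k-1}) \leqslant \mathrm e^{-2n}.
\]
There are at most $M4^n$ choices for the pair and the two sets.
So the probability that $G_0$ violates (iii) tends to $0$ as $n$ grows.

\medskip\noindent\emph{Dense sets that activate no pair.}
Let $S$ be a set of $s \geqslant 1$ vertices that activates no pair.
This condition does not depend on the random edges.
Put $s_i:=|S_i|$ and $x:=\min(s/n,\theta_0)$.

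Consider a pair $(i,j)$ of rank $k$, and let $y:=\min(s_i,s_j)/n$.
As the pair is not activated, $y<\theta_k=D_k^{-6}$.
Hence $D_k y^{1/6}<1$ and $y \leqslant x$, which give $D_ky \leqslant y^{5/6} \leqslant x^{5/6}$.
The expected number of edges between $S_i$ and $S_j$ is therefore
\[
\frac{D_ks_is_j}{n}=D_k\,y\,\max(s_i,s_j) \leqslant x^{5/6}(s_i+s_j).
\]
Summing over the pairs, the expected number of edges of $G_0[S]$ is at most $msx^{5/6}$.
We apply~\eqref{eq:tail} with the integer $\lceil 3s/2 \rceil$.
Since $2\mathrm e/3<2$ and $2mx^{5/6}<1$, the probability that $G_0[S]$ has at least $3s/2$ edges is at most $(2mx^{5/6})^{3s/2}$.

The number of sets of size $s$ is $\binom{mn}{s} \leqslant (\mathrm emn/s)^s \leqslant (3m/x)^s$.
Moreover,
\[
\frac{3m}{x}\,\big(2mx^{5/6}\big)^{3/2} \leqslant 9m^3x^{1/4} \leqslant 9m^3\theta_0^{1/4}=0.009.
\]
We have $\sum_{s \geqslant 1}0.009^s<0.01$.
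So with probability at least $0.99$, every non-empty set $S$ that activates no pair spans fewer than $3|S|/2$ edges.
In that case $G_0[S]$ has a vertex of degree at most $2$.
The same holds for every non-empty subset of $S$, since it activates no pair either.
Thus $G_0[S]$ is $3$-colorable, and $G_0$ satisfies (iv).

\medskip\noindent\emph{Vertices of large degree.}
Call a vertex \emph{bad} if it violates the bound of (ii) for some pair.
For a pair of rank $k$, a vertex in one of the two layers has $D_k$ neighbors in the other on average.
By Markov's inequality, it has more than $D_k^2$ with probability at most $1/D_k \leqslant \theta_0^3$.
So the expected number of bad vertices is at most $m^2\theta_0^3n$.
The probability that there are more than $n/4$ of them is at most $4m^2\theta_0^3<0.01$.

\medskip\noindent\emph{Short cycles.}
The expected number of cycles of length at most $g$ is at most $\sum_{\ell=3}^g(mn)^\ell(D_M/n)^\ell$, which does not depend on $n$.
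So the probability that there are more than $n/4$ of them tends to $0$.

\medskip
For large $n$, some outcome $G_0$ avoids all four bad events.
Delete its bad vertices and one vertex from each cycle of length at most $g$.
At most $n/2$ vertices are deleted.
The remaining graph $G$ has girth greater than $g$ and satisfies (i) and (ii).
It inherits (iii) and (iv) from $G_0$, because the thresholds refer to the fixed number $n$.
\end{proof}

From now on, $G$ is a graph given by Lemma~\ref{lem:random}.

\subsection{Sets with no straight vertex are 4-colorable}

Property (R1) says more than Lemma~\ref{lem:diagonal} requires: every pair that starts at $j$ has larger rank than every pair that ends at $j$.
We use this to deactivate all pairs by removing a single independent set.

\begin{lemma}\label{lem:four}
Let $A \subseteq V(G)$.
If $H_A$ has no straight vertex, then $\chi(A) \leqslant 4$.
\end{lemma}

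\begin{proof}
Let $R$ be the set of indices $j \in [m]$ that have a smaller neighbor in $H_A$.
As no vertex is straight, $A$ activates no pair $(j,\ell)$ with $j \in R$.

Let $I$ be the set of vertices that lie in some $A_j$ with $j \in R$ and have no neighbor in $A_{j+1} \cup \cdots \cup A_m$.
The set $I$ is independent.
Indeed, the ends of an edge of $G[A]$ lie in different layers, and the end in the earlier layer is not in $I$.
By Lemma~\ref{lem:random}(iv), it now suffices to show that $A \setminus I$ activates no pair.

Suppose that $A \setminus I$ activates a pair $(i,j)$, of rank $k$.
Then $A$ activates it too, so $j \in R$.
Let $j<\ell \leqslant m$, and let $k':=\rk(j,\ell)$.
By (R1) we have $k'>k$, and hence $D_{k'} \geqslant \theta_k^{-3}$.
Since $A$ does not activate $(j,\ell)$, one of $A_j$ and $A_\ell$ has fewer than $\theta_{k'}n$ vertices.
By Lemma~\ref{lem:random}(ii), the number of edges between $A_j$ and $A_\ell$ is at most
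\[
D_{k'}^2\,\theta_{k'}\,n=D_{k'}^{-4}\,n \leqslant \theta_k^{12}\,n.
\]
Every vertex of $A_j \setminus I$ is an end of such an edge for some $\ell>j$.
Therefore
\[
|A_j \setminus I| \leqslant m\,\theta_k^{12}\,n<\theta_k n.
\]
This contradicts the assumption that $A \setminus I$ activates $(i,j)$.
\end{proof}

We combine the three lemmas.

\main*

\begin{proof}
Let $G$ be given by Lemma~\ref{lem:random}, so that its girth is greater than $g$.
By (iii), an independent set of $G$ has at least $\theta_0n$ vertices in at most one layer.
With (i), this gives
\[
\alpha(G) \leqslant n+m\theta_0n \leqslant \tfrac32 n \leqslant 2|V(G)|/m.
\]

The layers form a proper $m$-coloring.
Suppose that $G$ has a proper coloring with fewer colors.
In each layer, some color appears on at least $n/(2m) \geqslant \theta_0n$ vertices.
Two layers share this color, which we just saw to be impossible.
Hence $\chi(G)=m$.

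Finally, let $A$ and $B$ be sets of vertices with $\chi(A) \geqslant 5$ and $\chi(B) \geqslant 5$.
By Lemma~\ref{lem:four}, both $H_A$ and $H_B$ have a straight vertex.
Lemma~\ref{lem:diagonal} gives an edge $e$ of $H_A$ with an end $x$, and an edge $e'$ of $H_B$ with an end $x' \neq x$.
Let $k$ be the rank of the pair with ends $x$ and $x'$.
Both $e$ and $e'$ have rank at most $k-1$, so
\[
|A_x| \geqslant \theta_{\rk(e)}\,n \geqslant \theta_{k-1}n
\qquad\text{and}\qquad
|B_{x'}| \geqslant \theta_{\rk(e')}\,n \geqslant \theta_{k-1}n.
\]
By (iii), an edge joins $A_x$ to $B_{x'}$.
Thus $A$ and $B$ are not anticomplete.
\end{proof}

\section{Direct consequence for tournaments}\label{sec:tournaments}

By the implication proved in~\cite{NSStour}, Theorem~\ref{thm:main} already refutes the conjecture on tournaments.
We carry out the usual translation through backedge graphs (see~\cite{KN24,NSStour}) to obtain the constant.

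\tournaments*

\begin{proof}
Let $G$ be a triangle-free graph of chromatic number $m$ given by Theorem~\ref{thm:main}, and fix a linear order on $V(G)$.
We define a tournament $T$ on $V(G)$.
For $u<v$, the arc goes from $v$ to $u$ if $uv \in E(G)$, and from $u$ to $v$ otherwise.
Below, $\chi$ refers to $G$ and $\dic$ to $T$.

Independent sets of $G$ are transitive in $T$, so $\dic(X) \leqslant \chi(X)$ for every set $X$.
Conversely, let $X$ be transitive in $T$.
If $u<v<w$ are in $X$ and $uv,vw \in E(G)$, then transitivity gives $uw \in E(G)$, and $G$ has a triangle.
So $G[X]$ has no straight vertex for this order, and is bipartite.
It follows that $\dic(V(T)) \geqslant m/2$.

Let $A$ and $B$ be as in the statement, and suppose that both have dichromatic number at least $9$.
Then $\chi(A),\chi(B) \geqslant 9$.
Let $P$ be the shortest initial segment of the order such that $\chi(A \cap P) \geqslant 5$ or $\chi(B \cap P) \geqslant 5$.
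As $A$ and $B$ are disjoint, exactly one of the two inequalities holds.

If $\chi(A \cap P) \geqslant 5$, then $\chi(B \setminus P) \geqslant 9-4=5$.
All arcs between $A \cap P$ and $B \setminus P$ follow the order.
So these two sets are anticomplete in $G$, contrary to the choice of $G$.
If $\chi(B \cap P) \geqslant 5$, then $A \setminus P$ is non-empty, and all arcs between $B \cap P$ and $A \setminus P$ go against the order.
An edge of $G[B \cap P]$ and a vertex of $A \setminus P$ then form a triangle of $G$, again a contradiction.
\end{proof}

\section{Semialgebraic graphs}\label{sec:semialgebraic}

Alon et al.~\cite{APPRS05} proved that a semialgebraic graph has two sets of linear size that are either completely joined or anticomplete.
For Conjecture~\ref{conj:ee}, we need sets of large chromatic number rather than large size.
The only property of $\chi$ that the partition below uses, besides monotonicity, is that $\chi(X \cup Y) \leqslant \chi(X)+\chi(Y)$.

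\subsection{Partitioning the chromatic number}

Let $G$ be a non-empty $(d,t)$-semialgebraic graph, defined by $f_1,\ldots,f_t$.
We add the polynomial $f_0(u,v):=\lVert u-v \rVert^2$.
The signs of $f_0,\ldots,f_t$ then determine adjacency for all $u,v \in V(G)$, including when $u=v$.

To avoid degenerate cases, we replace the vertices by small balls.
Fix $\eta>0$ smaller than every non-zero value $|f_i(u,v)|$ with $u,v \in V(G)$.
Around each vertex $v$, choose an open ball $B_v$ so small that, for all $i$, all $u \in V(G)$, and all $y \in B_v$, the numbers $f_i(u,y)$ and $f_i(u,v)$ lie in the same component of $\mathbb R \setminus \{-\eta,\eta\}$.
For an open set $U \subseteq \mathbb R^d$, let
\[
V(U):=\{v \in V(G) \mid B_v \cap U \neq \emptyset\}
\qquad\text{and}\qquad
\varphi(U):=\chi(V(U)).
\]
We record two facts.
\begin{itemize}
\item[(F1)] If $U_1,\ldots,U_k$ are open subsets of $U$ whose union is dense in $U$, then $V(U)=\bigcup_i V(U_i)$. Hence $\varphi(U) \leqslant \sum_i\varphi(U_i)$.
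\item[(F2)] For a vertex $u$, let $P_u(y):=\prod_{i=0}^t\big(f_i(u,y)^2-\eta^2\big)$.
If $U$ is open and connected and $u$ is mixed on $V(U)$, then $U$ meets $Z(P_u)$.
\end{itemize}
To see (F2), note that otherwise each $f_i(u,\cdot)$ stays in one component of $\mathbb R \setminus \{-\eta,\eta\}$ on $U$.
The sign of $f_i(u,v)$ is then the same for all $v \in V(U)$.
The polynomial $P_u$ is non-zero, since $P_u(u) \neq 0$, and its degree is bounded in terms of $t$.

The next lemma is a version of the Stone--Tukey theorem~\cite{ST42} for $\varphi$.

\begin{lemma}\label{lem:bisect}
Let $U_1,\ldots,U_k$ be open subsets of $\mathbb R^d$, and let $E$ be a $(k+1)$-dimensional vector space of real polynomials in $d$ variables.
There is a non-zero $h \in E$ such that, for every $i$,
\[
\varphi(U_i \cap \{h>0\}) \geqslant \varphi(U_i)/2
\qquad\text{and}\qquad
\varphi(U_i \cap \{h<0\}) \geqslant \varphi(U_i)/2.
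\]
\end{lemma}

\begin{proof}
Identify $S^k$ with the unit sphere of $E$ for some Euclidean norm.
Let $F_i$ be the set of those $h \in S^k$ with $\varphi(U_i \cap \{h>0\})<\varphi(U_i)/2$.
Under a small enough change of $h$, the finite set $V(U_i \cap \{h>0\})$ loses no vertex.
Hence $F_i$ is closed.
The complement of $Z(h)$ is dense, so by (F1) the set $F_i$ never contains both $h$ and $-h$.

Put $\Phi_i(h):=\dist(h,F_i)-\dist(-h,F_i)$, or $\Phi_i:=0$ if $F_i$ is empty.
By Theorem~\ref{thm:bu}, the maps $\Phi_1,\ldots,\Phi_k$ have a common zero $h$.
If one of $h$ and $-h$ were in $F_i$, then both would be.
So neither is, for any $i$.
\end{proof}

\begin{lemma}\label{lem:partition}
There is a constant $K \geqslant 1$, depending only on $d$ and $t$, with the following property.
For every power of two $r \geqslant 2$, there are sets $X_1,\ldots,X_{r/2} \subseteq V(G)$, not necessarily disjoint, such that $\chi(X_i) \geqslant \chi(G)/(Kr)$ for all $i$, and every vertex is mixed on $X_i$ for at most $Kr^{1-1/d}$ indices $i$.
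\end{lemma}

\begin{proof}
We iterate Lemma~\ref{lem:bisect} as in~\cite{GK15}.
Let $r=2^p$, and start with the single open set $\mathbb R^d$.
At step $q=0,\ldots,p-1$, there are $2^q$ current sets.
The polynomials of degree at most $\lceil 2^{q/d} \rceil$ in each variable form a space of dimension more than $2^q$.
Choose a polynomial $h_q$ in this space by Lemma~\ref{lem:bisect}, and split each current set into the parts where $h_q>0$ and where $h_q<0$.

We end with $r$ disjoint open sets, each with $\varphi \geqslant \chi(G)/r$.
Each is a union of components of $\mathbb R^d \setminus Z(h)$, where $h:=h_0\cdots h_{p-1}$ has degree $O_d(r^{1/d})$.
By Theorem~\ref{thm:components}, there are at most $K_1r$ components in all, for a constant $K_1$.
So at least $r/2$ of the $r$ sets consist of at most $2K_1$ components.
By (F1), each of these sets has a component with $\varphi \geqslant \chi(G)/(2K_1r)$.

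Let $U_1,\ldots,U_{r/2}$ be distinct components with this property, and put $X_i:=V(U_i)$.
By Theorem~\ref{thm:components}, each $Z(P_u)$ meets $O_{d,t}(r^{1-1/d})$ of them.
The lemma now follows from (F2).
\end{proof}

\subsection{From the partition to a clique}

\semialgebraic*

\begin{proof}
Suppose that $G$ has no two such sets.
Let $K$ be as in Lemma~\ref{lem:partition}, and let $r$ be the least power of two greater than $(4K\omega(G))^d$.
We show that $\chi(G) \leqslant Kr^2c$.
This proves the theorem with $C=4K(4K)^{2d}$.

Assume that $\chi(G)>Kr^2c$.
The sets $X_1,\ldots,X_{r/2}$ of Lemma~\ref{lem:partition} then satisfy $\chi(X_i)>rc$.
Let $W_i$ be the set of vertices of $G$ with no neighbor in $X_i$.
The sets $W_i$ and $X_i \setminus W_i$ are anticomplete.
The vertices of $X_i \cap W_i$ are isolated in $G[X_i]$, so $\chi(X_i \setminus W_i)=\chi(X_i) \geqslant c$.
Hence $\chi(W_i)<c$.

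The union $W$ of the sets $W_i$ has chromatic number less than $rc$.
So we can pick a vertex $u_i \in X_i \setminus W$ for every $i$.
Each $u_i$ has a neighbor in every $X_j$.

Say that two distinct indices $i$ and $j$ \emph{conflict} if $u_i$ and $u_j$ are equal or non-adjacent.
In that case $u_i$ is mixed on $X_j$.
So every index conflicts with at most $Kr^{1-1/d}$ others.
Choosing indices greedily, we find at least
\[
\frac{r/2}{Kr^{1-1/d}+1} \geqslant \frac{r^{1/d}}{4K}>\omega(G)
\]
indices, no two of which conflict.
The corresponding vertices form a clique, a contradiction.
\end{proof}

\section{Remarks and further directions}\label{sec:remarks}

Several natural weakenings of Conjecture~\ref{conj:ee} fail on the same graphs.
The bound on $\alpha(G)$ in Theorem~\ref{thm:main} shows that it does not help to assume a large fractional chromatic number, or a small independence ratio.
A graph with no $4$-cycle has a neighborhood hypergraph of VC-dimension at most $2$.
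So Theorem~\ref{thm:semialgebraic} does not extend to graphs of bounded VC-dimension, whatever bound one allows.

The four colors of Lemma~\ref{lem:four} come from two sources.
One is spent on the independent set $I$.
The other three are spent on a set that activates no pair.
Such a set is very sparse, but nothing prevents it from containing odd cycles.
We do not know how to save a color.

\begin{problem}
Does every triangle-free graph of large enough chromatic number have two anticomplete sets of chromatic number at least $4$?
\end{problem}

The dependence on $c$ in Theorem~\ref{thm:semialgebraic} cannot be sublinear, since shift graphs are triangle-free, semialgebraic in the plane, and of unbounded chromatic number.
We have not tried to optimize the dependence on the clique number.

\begin{problem}
What is the best exponent of $\omega(G)$ in Theorem~\ref{thm:semialgebraic}? Must it grow with $d$?
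\end{problem}

\end{document}
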